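# Surface holonomy determines surfaces up to thin homotopy exactly below $C^{1,1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorems of Chen and Hambly–Lyons say that holonomy determines a path up to thin homotopy. Kapranov asked whether the same holds for surfaces. We show that it does for Lipschitz surfaces, for $C^1$ surfaces, and in $C^{1,\alpha}$ for every $\alpha<1/2$. It fails in $C^{1,1/2}$ and in every smoother class, including $C^\infty$. The positive result extends to membranes of every dimension $k\ge2$, for $\alpha<1/k$.

## 1. Introduction

Tradler, Wilson and Zeinalian [TWZ] use iterated integrals to treat the holonomy of gerbes along surfaces in parallel with the holonomy of bundles along loops. They name non-abelian gerbes as the next goal.

For paths, the basic theorem is that holonomy forgets nothing except thin homotopy, meaning homotopy that sweeps out no area. Chen [Ch] proved this for piecewise regular paths and Hambly and Lyons [HL] for paths of bounded variation. See [Tl] for the $C^1$ version.

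Surface holonomy is invariant under homotopies that sweep out no volume [MP, SW]. Kapranov [Kap] constructed the universal translation-invariant non-abelian surface holonomy on $\mathbb R^n$, now called the *surface signature* [Lee]. He asked whether Chen's theorem holds for it [Kap, Question 2.5.6].

The best previous result is due to Bischoff and Lee [BL], who proved that it holds for piecewise linear surfaces. They point out that their method fails for general smooth surfaces, and leave that case open. In a related direction, White [Wh] showed that least mapping volume equals least mass of currents in dimensions at least three, and that the infimum is attained under regularity hypotheses.

We answer Kapranov's question in every Hölder class from $C^1$ upward, and in the Lipschitz class.

### Results

Fix $k\ge2$ and one of the classes
$$\text{Lipschitz},\qquad C^1,\qquad C^{1,\alpha}\ \text{ with }0<\alpha<1/k .$$
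Call maps of that class *admissible*. Put $\alpha=0$ in the first two cases, and $r=1+\alpha$.

A homotopy of maps of a $k$-manifold is *thin* if its differential has rank at most $k$ almost everywhere. For a $C^1$ homotopy this then holds everywhere. The *current* of a map $f$ is $[f](\omega)=\int f^*\omega$. By Stokes' theorem, thin homotopy rel boundary preserves it.

**Theorem 1.** Let $M$ be a $(k-1)$-connected smooth manifold without boundary. Let $\Sigma$ be a compact connected oriented $k$-manifold, possibly with boundary. Let $f_0,f_1:\Sigma\to M$ be admissible and agree on $\partial\Sigma$. They are joined by an admissible thin homotopy rel $\partial\Sigma$ if and only if $[f_0]=[f_1]$.

The main case comes with a uniform bound. Put $I=[0,1]^k$. A *bubble* is an admissible map on $\mathbb R^k$ that is constant outside $I$. The constant value is its *base point*. A bubble is *null* if its current is zero. Let $\|u\|$ be the Lipschitz constant of $u$ if $\alpha=0$, and the $\alpha$-Hölder seminorm of $Du$ otherwise.

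**Theorem 2.** Every null bubble $f$ in $\mathbb R^n$ has an admissible thin null-homotopy $F$, through bubbles with the same base point, such that $\|F\|\le C(k,n,\alpha)\|f\|$.

**Theorem 3.** There is a $C^\infty$ null bubble in $\mathbb R^{k+1}$ that has no thin null-homotopy of class $C^{1,1/2}$ in any $\mathbb R^n\supset\mathbb R^{k+1}$.

For surfaces these results meet. For $k\ge3$ we leave the range $1/k\le\alpha<1/2$ open.

**Corollary 4.** Let $k=2$. The following hold when maps and homotopies are Lipschitz, $C^1$, or $C^{1,\alpha}$ with $\alpha<1/2$.

1. Two maps of a closed connected oriented surface into a simply connected manifold are thinly homotopic if and only if every abelian gerbe with connection has the same holonomy along both.
2. Two discs in $\mathbb R^n$ with the same boundary are thinly homotopic rel boundary if and only if they have the same surface signature.

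For the target $\mathbb R^n$ with $n\ge3$, both statements fail in $C^{1,\alpha}$ for $\alpha\ge1/2$ and in every class from $C^2$ to $C^\infty$.

Part 2 is the content of Kapranov's question, since the theorems for paths already determine the boundary.

*Proof.* The trivial gerbe with 2-form $tB$ has holonomy $\exp(it[f](B))$. So equal holonomies give equal currents. Conversely, along a homotopy the holonomy changes by the exponential of the integral of the 3-curvature [TWZ, §5]. That integral vanishes if the homotopy is thin.

By [BL], the signature is equivalent to two pieces of data: the path signature of the boundary, and the integrals of all polynomial 2-forms over the disc with its boundary coned off. For Lipschitz discs we take this as the definition. So discs with the same boundary have equal signatures exactly when they have equal currents. Now apply Theorems 1 and 3. ∎

### Method

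The sheets of a null bubble can cancel along very complicated sets, and we never try to match them. Instead we show that a null bubble is thinly homotopic, with uniform bounds, to a sum of much smaller *null* bubbles. We then iterate inside the $(k+1)$-cube.

The iteration follows Kaufman [Kau] and Wenger–Young [WY]. Lemma 6 is the Hurewicz argument used in [BL]. Lemma 8 is a count in the style of Yomdin [Yo]. Section 4 adapts the random projections of Federer and Fleming [FF].

Fix exponents
$$r<p<q<1+1/k .$$
This is where we use $\alpha<1/k$. Constants $C$, and those implicit in $\asymp$, depend only on $k,n,\alpha,p,q$. Constants $C_\eta$ may also depend on $\eta$.

## 2. Bubbles

By the area formula, a Lipschitz homotopy is thin exactly when its image has zero $(k+1)$-dimensional Hausdorff measure. We take homotopies to be stationary near their ends. Unless stated otherwise, a homotopy of bubbles may move the base point.

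Rescaling the domain by a factor $s$ multiplies $\|u\|$ by $s^{-r}$. For a bubble, $C\|b\|$ bounds both the derivative and the diameter of the image. Define its *weight* by
$$\operatorname{wt}(b)=\|b\|^{k/r}.$$
This is the volume over which $b$ must be spread to have seminorm one. A sum of maps supported in non-overlapping cubes has seminorm at most twice the supremum of their seminorms.

**Sums.** Put $D=[-1,2]^k$. Fix a smooth cutoff $\zeta$ equal to $1$ near $I$ and supported in the interior of $D$. Take non-overlapping cubes $Q_a\subset I$, with homotheties $T_a:Q_a\to D$. A *sum*, based at $y$, of bubbles $b_a$ with base points $y_a$ is
$$y+\sum_a\Big(b_a(T_ax)-y_a+\zeta(T_ax)(y_a-y)\Big).\tag{1}$$
We call the segments from $y$ to $y_a$ *whiskers*. In a simply connected open set $U\subset\mathbb R^n$ we allow arbitrary admissible paths as whiskers.

The usual homotopies that make $\pi_k$ an abelian group move the cubes, regroup terms, cancel a bubble against its mirror image, and change whiskers. They stay within the images of the bubbles together with Lipschitz images of two-dimensional sets. Since $k\ge2$, they are thin.

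Thus the thin homotopy classes of bubbles in $U$ form an abelian group $\Gamma(U)$, and admissible maps induce homomorphisms. By adding a whisker, a thin homotopy between bubbles with the same base point can be made to fix that point.

**Uniformity.** Consider a family of formal sums in $\mathbb R^n$, each having a bounded number of terms with bounded seminorms and base points. We write $X\approx X'$ if the corresponding sums (1), formed on a fixed arrangement of cubes, are joined by thin homotopies that are uniformly bounded in the admissible norm.

The usual homotopies are uniformly bounded if the cubes are dyadic with sides bounded below and the whiskers are moved linearly. Indeed, only finitely many arrangements occur. So we may apply the abelian group laws to $\approx$ any bounded number of times.

**Lemma 5 (packing).**

(a) Suppose $b_1,\dots,b_m$ have at most $l$ distinct base points, in a set of diameter $d$. They have a sum $S$ with
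$$\operatorname{wt}(S)\le C\Big(\sum\operatorname{wt}(b_a)+l\,d^{k/r}\Big).$$
In a bounded family, $S\approx\sum b_a$.

(b) Suppose countably many bubbles have a common base point and finite total weight. There is a bubble with that base point, with current $\sum[b_a]$, and with weight at most $C\sum\operatorname{wt}(b_a)$.

*Proof.* Dyadic cubes of total volume at most one fit in $I$ without overlap: place them in order of decreasing size. Let $w_a$ be the weights divided by their total, which we may assume is nonzero.

For (a) with one base point, use cubes of volume $\asymp w_a+1/m$. In general, first combine the bubbles at each base point, then attach whiskers, then combine again.

For (b), choose $L_a\ge1$ tending to infinity with $\sum L_aw_a\le2$, and use cubes of volume $\asymp L_aw_a$. The seminorms of the rescaled terms tend to zero, so the series converges in the admissible norm. ∎

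Call a bubble *polyhedral* in $U$ if it is smooth and its image lies in a finite union of affine simplices in $U$ of dimension at most $k$.

**Lemma 6.** Let $U$ be open and $(k-1)$-connected. If $b_1,\dots,b_m$ are polyhedral and $\sum[b_a]=0$, then $\sum b_a=0$ in $\Gamma(U)$.

*Proof.* Triangulate $U$ so that the images lie in the $k$-skeleton $Y$, which is $(k-1)$-connected. Form the sum with smooth whiskers in $Y$. Its current is the simplicial cycle representing its homology class. By the Hurewicz theorem it is null-homotopic in $Y$.

It remains to smooth the homotopy. Replace $Y$ by a finite subcomplex containing it. For the vertices $v$, take a smooth partition of unity $\varphi_v$ near $Y$ subordinate to the sets
$$\{x:\operatorname{dist}(x,Y)<\operatorname{dist}(x,Y\setminus\operatorname{star}v)\},$$
where stars are open. Then $\pi=\sum\varphi_v\,v$ maps a neighbourhood of $Y$ smoothly into $Y$ and preserves each closed simplex. Approximate the homotopy smoothly and compose with $\pi$. Correct the ends by linear homotopies within simplices. The result lies in $Y$, so it is thin. ∎

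For an oriented $(k+1)$-dimensional simplex or prism $P$, let $\beta_P$ be a smooth degree-one bubble onto $\partial P$, based at a vertex. We take it to be an affine image of a fixed model.

## 3. Two estimates in the domain

We use the covering lemma for slowly varying norms [Hö, §1.4]. Suppose norms $|\cdot|_x$ are given on an open set, and that whenever $|x'-x|_x$ is small, $x'$ lies in the set and $|\cdot|_{x'}\asymp|\cdot|_x$. For small $\varepsilon$ there is then a locally finite family of $\varepsilon$-balls with these properties:

- Each ball meets a bounded number of others.
- The balls still cover after shrinking by a prescribed factor.
- There is a partition of unity supported in the half-size balls, with derivatives bounded in the given norms.

For a Lipschitz function $\tau\ge0$ and the norms $|\xi|/\tau(y)$ on $\{\tau>0\}$, we call this a *Whitney partition at scale $\tau$*.

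Let $b$ be a bubble with $\|b\|\le1$. Let $s_1(x)\ge\dots\ge s_k(x)$ be the singular values of $Db(x)$. Put
$$\Theta_b(x,t)=\prod_{i=1}^k\max\big(1,\;s_i(x)\,t^{-\alpha/r}\big).$$
This measures the cost of cutting $b$ into pieces of size $t$. If $\alpha=0$ then $\Theta_b=1$.

**Lemma 7.** Let $\tau\ge0$ be $C$-Lipschitz on $\mathbb R^n$, with $\tau\le C$ on the image of $b$. Fix a small constant $\varepsilon$. Then $I\cap\{\tau\circ b>0\}$ is a locally finite union of non-overlapping simplices $S$. There are points $x_S$ and sets $S\subset S^*\subset D$ of bounded overlap such that, with $\tau_S=\tau(b(x_S))$:

(a) $b(S^*)\subset B(b(x_S),\varepsilon\tau_S)$, and $\operatorname{diam}S\le C\tau_S^{1/r}$.

(b) After $S$ is identified affinely with the standard simplex, $b|_S$ has derivative and seminorm at most $C\tau_S$.

(c) $\displaystyle\tau_S^{k/r}\le C\int_{S^*}\Theta_b(x,\tau_S)\,dx$.

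*Proof.* With $t=\tau(b(x))$, set
$$|\xi|_x=t^{-1/r}|\xi|+t^{-1}|Db(x)\xi|,$$
omitting the second term if $\alpha=0$. If $|x'-x|_x\le\varepsilon'<1$, then $|b(x')-b(x)|\le2\varepsilon't$. If $\alpha>0$, also $|Db(x')-Db(x)|\le t^{\alpha/r}$. So these norms vary slowly.

Take a cover as above, and insert a parallelepiped between each shrunken ball and the full ball. Remove from each parallelepiped the earlier ones, intersect with $I$, and triangulate. This gives a bounded number of simplices per ball. Let $S^*$ be the full ball and $x_S$ its centre.

Parts (a) and (b) follow from the definition of the norm. Part (c) holds because $S^*$ has volume $\asymp\tau_S^{k/r}/\Theta_b(x,\tau_S)$ for every $x\in S^*$. ∎

**Lemma 8.** Let $p'=p/(p-1)$. For every $y\in\mathbb R^n$,
$$\int_D\Theta_b\big(x,|b(x)-y|\big)^{p'}dx\le C .$$
On $\{b=y\}$, where $Db=0$ almost everywhere, the integrand is taken to be $1$.

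*Proof.* Assume $\alpha>0$. Let $t$ and $N_1\ge\dots\ge N_k\ge1$ be powers of two. Let $X$ be the set of $x\in D$ with
$$t/2<|b(x)-y|\le t,\qquad N_i\le\max\big(1,s_i(x)^{1/\alpha}t^{-1/r}\big)<2N_i .$$
On $X$ the integrand is $\asymp(\prod N_i)^{\alpha p'}$, and $\alpha p'<r$ because $p>r$. So it suffices to prove, for fixed $N_1,\dots,N_k$, that
$$\sum_t|X|\le C\prod N_i^{-r}.\tag{2}$$

This is clear if $N_1=1$. Otherwise let $j$ be the last index with $N_j>1$. Put $\ell_i=N_it^{1/r}$ for $i\le j$, and $\ell_{j+1}=t^{1/r}$. On $X$ we have $\ell_i^\alpha\le s_i\le2\ell_i^\alpha$ for $i\le j$. Put $c=2^{-1/\alpha}$.

Fix $x_0\in X$ and $i\le j$. Choose orthonormal coordinates in the domain and target that diagonalize $Db(x_0)$. On $B(x_0,c\ell_i)$, the map
$$\big(b^1/s_1(x_0),\dots,b^i/s_i(x_0)\big)$$
has derivative within $1/2$ of the projection $\operatorname{pr}$ onto the first $i$ coordinates. Its values on $X$ vary by at most $2t^{1/r}$. Hence any two points of $X$ in this ball satisfy
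$$|\operatorname{pr}(x-x')|\le|\operatorname{pr}^\perp(x-x')|+4t^{1/r}.$$
So $X\cap B(x_0,c\ell_i)$ is covered by $C(\ell_i/\ell_{i+1})^{k-i}$ balls of radius $c\ell_{i+1}$ centred on $X$.

On a ball of radius $c\ell_{j+1}$, the map $b$ is within $t$ of its linearization. So the part of $X$ in that ball has measure at most $C\ell_{j+1}^k\prod N_i^{-\alpha}$. Also
$$\prod_{i\le j}(\ell_i/\ell_{i+1})^{k-i}=(\ell_1/\ell_{j+1})^k\prod N_i^{-1}.$$
Multiplying gives $|X\cap B(x_0,c\ell_1)|\le C\ell_1^k\prod N_i^{-r}$.

The ball $B(x_0,c\ell_1)$ lies in the set $Z_t=\{\ell_1^\alpha/2\le s_1\le3\ell_1^\alpha\}\subset I$. Covering $X$ by such balls with bounded overlap gives $|X|\le C|Z_t|\prod N_i^{-r}$. The sets $Z_t$ have bounded overlap as $t$ varies, which proves (2). ∎

## 4. Cutting in the target

If $K$ is locally Lipschitz near the images of bubbles $b_i$, then $\sum[K\circ b_i]=K_\#\sum[b_i]$. So cuts made by maps of the target preserve nullity. We now construct such cuts at a variable scale.

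The data are a $1$-Lipschitz function $\rho\ge0$ on $\mathbb R^n$ with finite zero set $E$, and a locally finite set $\mathcal C$ of *centres* with
$$\operatorname{dist}(y,\mathcal C)\le C\rho(y).$$

Take a Whitney partition $\varphi_a$ at scale $\rho$, with balls $B_a$ of overlap at most $\nu=\nu(n)$. Assign each ball to a point of $\mathcal C$ nearest to its centre. Let $\theta_c$ be the sum of the $\varphi_a$ assigned to $c$. Near $e\in E$ we have $\theta_e=1$, so the $\theta_c$ extend to a smooth partition of unity on $\mathbb R^n$.

### A random projection

Choose independent numbers $\omega_c$, uniform in $[1,2]$. Let $\lambda(y)\in[0,2]$ be the largest of the numbers $\omega_c\theta_c(y)$ minus the $(k+2)$-nd largest, padding the list with zeros.

The function $\lambda$ is locally Lipschitz, is at least $1$ near $E$, and satisfies $|\nabla\lambda|\le C/\rho$. Hence $\tau=\rho\lambda$ is $C$-Lipschitz. For a small constant $\varepsilon$, each $\omega_c\theta_c$ varies by at most $\lambda(y)/8$ on $B(y,\varepsilon\tau(y))$. On that ball $\rho$ and $\lambda$ are within a factor two of their values at $y$.

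The largest of the numbers is at least $1/\nu$. Suppose $\lambda(y)\le s\le1/(2\nu)$. Then $k+2$ of the numbers are within $s$ of each other and have $\theta_c(y)\ge1/(4\nu)$. Given one of the corresponding $\omega_c$, each of the other $k+1$ lies in an interval of length $8\nu s$. There are at most $2^\nu$ choices of indices, so $\mathbb P(\lambda(y)\le s)\le Cs^{k+1}$. Since $kq<k+1$,
$$\mathbb E\,\lambda(y)^{-kq}\le C.\tag{3}$$
For a fixed bubble $b$, the Lipschitz function $\lambda\circ b$ therefore has $\int_D(\lambda\circ b)^{-kq}<\infty$ almost surely. As $kq>k$, it follows that **almost surely $\lambda>0$ on the image of $b$.**

Now take a second Whitney partition, at scale $\tau$. Assign each of its balls to a $c$ that maximizes $\omega_c\theta_c$ at the centre of the ball. Let $\psi_c$ be the sum of the functions assigned to $c$.

If $\psi_c(y)\ne0$, then $\omega_c\theta_c(y)$ differs from the maximum by less than $\lambda(y)$. So there are at most $k+1$ such $c$. Each has $\theta_c(y)>0$, and hence $|c-y|\le C\rho(y)$.

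Thus $\psi=(\psi_c)$ maps $\{\lambda>0\}$ smoothly into the $k$-skeleton of the abstract simplex $\Delta$ with vertex set $\mathcal C$. It is constant near each point of $E$. Let $\Phi:\Delta\to\mathbb R^n$ be the affine map sending each vertex to the corresponding centre, and put $\Pi=\Phi\circ\psi$.

### The cuts

Divide the balls $B_a$ into *groups*, so that all balls in group $j$ are assigned to the same centre $c_j$. Assume that only the groups $1,\dots,J$ meet a neighbourhood of the bubbles under consideration. Let $V_j$ be the union of the balls in group $j$, and let $\chi_j$ be the sum of their $\varphi_a$. Put
$$K_j(y)=y+(\chi_1+\dots+\chi_j)(y)\,\big(\Pi(y)-y\big),$$
with $K_j(e)=e$ for $e\in E$. Near the bubbles, $K_0=\mathrm{id}$ and $K_J=\Pi$. Off $E$, for $l=0,1,2$,
$$|\nabla^l\psi|\le C\tau^{-l},\qquad|\nabla^l(K_j-\mathrm{id})|\le C\rho\,\tau^{-l}.\tag{4}$$
In particular $K_j$ is locally Lipschitz on $\{\lambda>0\}$, including at $E$.

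For a bubble $b$ with $\|b\|\le1$ and $\rho\le C$ on its image, set
$$A_j(b)=\int_{D\cap b^{-1}(V_j)}\Theta_b\big(x,\rho(b(x))\big)\,\lambda(b(x))^{-k}\,dx,\qquad A(b)=\sum_jA_j(b).$$

Given $m$ such bubbles, let $\mu$ be the sum of their push-forwards of Lebesgue measure on $D$. On $V_j$ we have $|y-c_j|\le C\rho(y)$. Apply Minkowski's inequality with (3), then Hölder's inequality with Lemma 8. This gives
$$\mathbb E\Big(\sum_{i=1}^mA_j(b_i)\Big)^q\le C\Big(\mu(V_j)^{1/p}\,m^{1-1/p}\Big)^q.\tag{5}$$

For an integral simplicial chain in $\Delta$, define
$$\operatorname{wt}\Big(\sum n_\sigma\sigma\Big)=\sum|n_\sigma|\,(\operatorname{diam}\Phi\sigma)^{k/r}.$$

**Lemma 9.** Suppose $\lambda>0$ on the image of $b$. Apply Lemma 7 with $\tau=\rho\lambda$. Put $\rho_S=\rho(b(x_S))$ and $\mathcal S_j=\{S:b(S^*)\subset V_j\}$. Then:

(a) $\sum_{S\in\mathcal S_j}\rho_S^{k/r}\le CA_j(b)$.

(b) There are bubbles $e_{S,j}$ based at $c_j$, with $\|e_{S,j}\|\le C\rho_S$, such that
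$$\sum_{S\in\mathcal S_j}[e_{S,j}]=[K_{j-1}\circ b]-[K_j\circ b].$$

(c) The current $[\psi\circ b]$ is a simplicial $k$-cycle of weight at most $CA(b)$.

*Proof.* We have $\Theta_b(x,\rho\lambda)\le C\lambda^{-k\alpha/r}\Theta_b(x,\rho)$. So Lemma 7(c) gives
$$\rho_S^{k/r}\le C\int_{S^*}\Theta_b(x,\rho\circ b)\,(\lambda\circ b)^{-k}.$$
Bounded overlap now proves (a).

If the constant in Lemma 7 is small, then $\chi_j$ vanishes near $b(S)$ whenever $S\notin\mathcal S_j$. In particular every $S$ belongs to some $\mathcal S_j$.

For (b), let $G$ be the linear homotopy from $K_j\circ b$ to $K_{j-1}\circ b$. Let $e_{S,j}$ be $G\circ\beta_{S\times[0,1]}$ with a straight whisker to $c_j$. The whisker has length at most $C\rho_S$. The seminorm bound follows from (4), Lemma 7(b) and the chain rule.

Over the other simplices, and over $b^{-1}(E)$, the homotopy is stationary. So the currents $G_\#(S\times[0,1])$ for $S\in\mathcal S_j$ add up to $G_\#(I\times[0,1])$. Take boundaries. The set $\partial I\times[0,1]$ maps into a segment and contributes nothing.

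For (c), the current is simplicial by the constancy theorem. By (4), each $\psi\circ b|_S$ has $k$-volume at most $C$. It meets the interiors only of simplices $\sigma$ with $\operatorname{diam}\Phi\sigma\le C\rho_S$. Sum over $S$ and use (a). ∎

## 5. Decomposition into small null bubbles

We use the cuts twice. The first use breaks a null bubble into null clusters of small diameter.

**Proposition 10.** Fix $0<\delta<1$. For the family of null bubbles $f$ based at $0$ with $\|f\|\le1$,
$$f\approx\sum_j\sum_{i=1}^{m_j}b_{ji},\qquad\sum_j\big(m_j\delta^{k/r}\big)^q\le C,\qquad\sum_jm_j\le C\delta^{-k}.$$
For each $j$, the $b_{ji}$ have a common base point within $C\delta$ of $f(I)$. They satisfy $\|b_{ji}\|\le C\delta$ and $\sum_i[b_{ji}]=0$.

The identity also holds in $\Gamma(U)$ for any $(k-1)$-connected open set $U$ containing the $C\delta$-neighbourhood of $f(I)$.

*Proof.* Take $\rho\equiv\delta$ and $\mathcal C=\delta\mathbb Z^n$, and make each ball its own group. Use (5) with $m=1$, and also (3) with the bound $\Theta_f(x,\delta)\le C\delta^{-k\alpha/r}$. By Markov's inequality we can choose the $\omega_c$ so that $\lambda>0$ on $f(I)$ and
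$$\sum_jA_j(f)^q\le C,\qquad\sum_jA_j(f)\le C\delta^{-k\alpha/r}.$$
The partition of $I$ into simplices is finite here. Let the $b_{ji}$ be the bubbles $e_{S,j}$ of Lemma 9. Their number satisfies $m_j\delta^{k/r}\le CA_j(f)$, which gives both bounds. For each $j$ their currents add to zero, because every $K_j\circ f$ is null.

By Lemma 6,
$$\beta_{I\times[0,1]}=\sum_S\beta_{S\times[0,1]}\quad\text{in }\Gamma\big(\mathbb R^k\times(-1,2)\big).$$
Compose this identity with the linear homotopy $G$ of Lemma 9, extended linearly in time. The left side becomes $K_{j-1}\circ f-K_j\circ f$, since $G$ maps the sides of the prism into a segment. Terms with $S\notin\mathcal S_j$ vanish, since $G$ is thin on $S\times[0,1]$. Summing over $j$ gives
$$f-\Pi\circ f=\sum_{j,i}b_{ji}.$$

Choose a smooth bubble $f_0$ so close to $f$ that the linear homotopy between them stays in $\{\lambda>0\}$. Its composition with $\Pi$ is thin. So $\Pi\circ f$ is thinly homotopic to $\Pi\circ f_0$, which is null and polyhedral. This is zero by Lemma 6. We have proved the identity in $\Gamma(\mathbb R^n)$ and in $\Gamma(U)$.

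Uniformity follows by compactness. The null bubbles based at $0$ with $\|f\|\le1$ are compact in $C^1$ if $\alpha>0$. The Lipschitz ones are compact in $C^0$, and include the $C^1$ ones.

For all members of this compact set near a given $f$, keep the same $\omega_c$, simplices, sets $\mathcal S_j$, map $f_0$, and homotopies from Lemma 6. There are only finitely many simplices, so the estimates on each $S$ persist with doubled constants. The vanishing of $\chi_j$ on the image of $S\notin\mathcal S_j$ also persists. The resulting homotopies are uniformly bounded on this neighbourhood, and finitely many neighbourhoods suffice. ∎

A single cluster may still carry most of the weight. The second use of the cuts splits it, at the scales on which it is actually concentrated.

**Proposition 11.** Fix $m$ and $0<\eta<1$. Consider bubbles $b_1,\dots,b_m$ based at $0$, with $\|b_i\|\le1$ and $\sum[b_i]=0$. Then $\sum b_i\approx\sum g_a$, where every $g_a$ is null and
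$$\sum_a\operatorname{wt}(g_a)^q\le C\eta^{q/p-1}m^q+C_\eta m .$$
The identity also holds in $\Gamma(B(0,C))$.

*Proof.* **Scale and centres.** The measure $\mu$ has mass $3^km$ and is supported in $B(0,C)$. Using open balls, put
$$\rho(y)=\max\{t\ge0:\mu(B(y,t))\le\eta m\}.$$
This function is $1$-Lipschitz, and $|\rho(y)-|y||\le C$. Every closed ball $\bar B(y,\rho(y))$ has mass at least $\eta m$. So the zero set $E$ is finite. It contains $0$. Near $e\in E$ we have $\rho(y)=|y-e|$, because small punctured neighbourhoods of $e$ have small mass.

Choose the points of $E$ as the first centres. Then consider the points $y\notin E$ at distance at least $3\rho(y)$ from all centres chosen so far. They form a closed set. If it is nonempty, add a point of it with least $\rho$, and repeat.

The successive values of $\rho$ are nondecreasing, so the balls $\bar B(c,\rho(c))$ are disjoint. The process therefore stops with $|\mathcal C|\le C/\eta$. We then have $\operatorname{dist}(y,\mathcal C)\le3\rho(y)$ for all $y$, and $\mathcal C\subset B(0,C)$.

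**Groups.** Each Whitney ball has mass at most $\eta m$, and their masses total at most $Cm$. List the balls assigned to each centre, and close a group whenever its masses total at least $\eta m$. Any remaining balls form one more group for that centre. Then
$$J\le C/\eta,\qquad\mu(V_j)\le2\eta m,\qquad\sum_j\mu(V_j)\le Cm .$$
Apply (5) to the whole family, and also to each bubble separately. By Markov's inequality we can choose the $\omega_c$ so that $\lambda>0$ on all the images and
$$\sum_j\Big(\sum_iA_j(b_i)\Big)^q\le C\eta^{q/p-1}m^q,\qquad\sum_iA(b_i)^q\le C_\eta m.\tag{6}$$

**A matrix of bubbles.** Lemmas 9 and 5(b) give bubbles $e_{ij}$ based at $c_j$ with
$$[e_{ij}]=[K_{j-1}\circ b_i]-[K_j\circ b_i],\qquad\operatorname{wt}(e_{ij})\le CA_j(b_i).$$
Their column and row sums are
$$\sum_i[e_{ij}]=0,\qquad\sum_j[e_{ij}]=[b_i]-\Phi_\#z_i,\tag{7}$$
where $z_i=[\psi\circ b_i]$. We have $\sum z_i=0$ and $\operatorname{wt}(z_i)\le CA(b_i)$.

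**The simplicial remainder.** We claim that there is a linear operator $H$ from $k$-cycles of $\Delta$ to $(k+1)$-chains with
$$\partial Hz=z,\qquad\operatorname{wt}(Hz)\le C_\eta\operatorname{wt}(z).$$
Remove the vertices one at a time in a fixed order. To remove $c$, let $c'$ be a nearest other remaining centre. Let $z'$ be the part of $z$ made of simplices containing $c$. Replace $z$ by
$$z-\partial(c'*z')=(z-z')+c'*\partial z'.$$
Here $*$ is the join, and a simplex with a repeated vertex is zero. The new cycle omits $c$, because $\partial z'=-\partial(z-z')$.

Each simplex of $z'$ has diameter at least $|c-c'|$ in $\mathbb R^n$. So joining it with $c'$ at most doubles its diameter, and each step multiplies weights by at most a constant. When one vertex remains, the cycle is zero. The sum of the joins defines $H$ and proves the claim.

By linearity $\sum_iHz_i=0$. So the simplices of the chains $Hz_i$, counted with multiplicity, can be paired with oppositely oriented copies in the other chains.

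For each oriented simplex $\sigma$ and each $i<i'$, count the pairs with $\sigma$ in $Hz_i$ and $-\sigma$ in $Hz_{i'}$. Pack that many copies of $\Phi\circ\beta_\sigma$ into one bubble by Lemma 5(b). Assign this *packet* to $i$, and its mirror image to $i'$.

The number of packets is bounded in terms of $m$ and $\eta$, and they cancel in pairs. The packets assigned to $i$ have total current $\Phi_\#z_i$ and total weight at most $C_\eta A(b_i)$.

**Rows and columns.** Using Lemma 5(a), let $S_j$ be a sum of $e_{1j},\dots,e_{mj}$. Let $R_i$ be a sum of $b_i$, the mirror images of $e_{i1},\dots,e_{iJ}$, and the mirror images of the packets assigned to $i$.

By (7), all the $R_i$ and $S_j$ are null. Cancelling mirror images gives
$$\sum_iR_i+\sum_jS_j\approx\sum_ib_i .$$
This is uniform because the number of terms and their seminorms are bounded in terms of $m$ and $\eta$.

The terms of $S_j$ have one base point. The terms of $R_i$ have at most $C/\eta$ base points, all in $B(0,C)$. Hence
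$$\operatorname{wt}(S_j)\le C\sum_iA_j(b_i),\qquad\operatorname{wt}(R_i)\le C_\eta\big(1+A(b_i)\big).$$
Now (6) gives the estimate. All the bubbles and whiskers lie in $B(0,C)$. ∎

**Corollary 12.** Fix $0<\varepsilon<1$. For the family of null bubbles $f$ based at $0$ with $\|f\|\le1$,
$$f\approx\sum_ag_a,\qquad\sum_a\operatorname{wt}(g_a)^{1+1/k}\le\varepsilon,$$
where the $g_a$ are null and lie within $\varepsilon$ of $f(I)$. The identity also holds in $\Gamma(U)$ for any $(k-1)$-connected open set $U$ containing the $\varepsilon$-neighbourhood of $f(I)$.

*Proof.* Apply Proposition 10. Then apply Proposition 11 to each cluster, translated and divided by $C\delta$. Scaling back gives
$$\sum_a\operatorname{wt}(g_a)^q\le C\delta^{kq/r}\sum_j\big(\eta^{q/p-1}m_j^q+C_\eta m_j\big)\le C\eta^{q/p-1}+C_\eta\delta^{k(q/r-1)}.$$
Choose first $\eta$ and then $\delta$ so that this is at most $\varepsilon$ and $C\delta<\varepsilon$. All the weights are then below one, so the exponent $q$ may be raised to $1+1/k$. ∎

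## 6. Proofs of Theorems 2 and 1

Fix a smooth function $\kappa:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. For a bubble $g$ based at $y$, put
$$\hat g(x,t)=y+\kappa(t)\big(g(x)-y\big).$$
This null-homotopy is usually not thin, but $\|\hat g\|\le C\|g\|$. A *filling* of $g$ is an admissible map on $\mathbb R^k\times[0,1]$ that agrees with $\hat g$ for $x\notin I$ and near $t=0,1$.

**Lemma 13.** Every null bubble $f$ has a filling $F$ with $\|F-\hat f\|\le C\|f\|$ and the following structure. There are finitely many disjoint closed cubes $W_a$ in the interior of $I\times[0,1]$, of total volume at most $1/2$, outside which $F$ is thin. On $W_a$ it is a rescaled copy of $\hat g_a$, where $g_a$ is null and
$$\|g_a\|\operatorname{side}(W_a)^{-r}\le\tfrac12\|f\| .$$

*Proof.* We may assume that $\|f\|=1$ and that the base point is $0$. Apply Corollary 12 with a small constant $\varepsilon$, and let $N$ bound the number of terms. Choose dyadic lengths
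$$d_a\asymp\operatorname{wt}(g_a)^{1/k}+(\varepsilon/N)^{1/(k+1)}\quad\text{with}\quad d_a^r\ge2\|g_a\| .$$
Then $\sum d_a^{k+1}\le C\varepsilon$. So for small $\varepsilon$, cubes of sides $2d_a$ fit in $I\times[0,1]$. Let $W_a$ be the concentric cubes of sides $d_a$. As $f$ varies, only finitely many configurations occur.

Define $F'$ for $t\le1/3$ to be the based thin homotopy from $f$ to the sum (1) of the $g_a$, with $y=0$. Let $\ell_a\le1/3$ be the side of $T_a^{-1}(I)$. For $t\ge1/3$ put
$$F'(x,t)=\sum_a\Big(\kappa\Big(\frac{t-1/3}{\ell_a}\Big)\big(g_a(T_ax)-y_a\big)+\kappa(3t-2)\,\zeta(T_ax)\,y_a\Big).$$
On the cube $W_a'=T_a^{-1}(I)\times[1/3,1/3+\ell_a]$ this is a rescaled $\hat g_a$. At all other points with $t\ge1/3$ it takes values in the whiskers. So $F'$ is thin outside the $W_a'$.

By the disc theorem there is a diffeomorphism of $I\times[0,1]$, equal to the identity near the boundary, that maps each $W_a$ onto $W_a'$ by a homothety. Finitely many such diffeomorphisms serve for all $f$. Let $F$ be the composition of $F'$ with the appropriate one. ∎

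**Proof of Theorem 2.** Let $F_0=\hat f$, and let $F_1$ be the filling from Lemma 13. Obtain $F_{s+1}$ from $F_s$ by replacing each rescaled $\hat g$ with the rescaled filling of $g$ given by the lemma.

The cubes of generation $s$ have total volume at most $2^{-s}$. Each such cube $W$ carries a bubble $g$ with $\|g\|\operatorname{side}(W)^{-r}\le2^{-s}\|f\|$. So $F_{s+1}-F_s$ is admissible, is supported in these cubes, and satisfies
$$\|F_{s+1}-F_s\|\le C2^{-s}\|f\| .$$
Hence $F_s$ converges in the admissible norm to a null-homotopy $F$ with $\|F\|\le C\|f\|$. Outside the cubes of generation $s$ we have $F=F_s$, which is thin there. So $F$ has rank at most $k$ almost everywhere. ∎

**Proof of Theorem 1.** Necessity is Stokes' theorem. For sufficiency, embed $M$ in $\mathbb R^n$ with an open tubular neighbourhood $U$. It is enough to find the homotopy in $U$ and then retract it to $M$.

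First, every null bubble $f$ in $U$ is zero in $\Gamma(U)$. After translating and scaling, Corollary 12 writes $f$ as a sum of null bubbles that have arbitrarily small seminorm and lie arbitrarily close to $f(I)$. Their null-homotopies from Theorem 2 stay in $U$.

It remains to reduce to bubbles. Fix $y\in U$.

Suppose $\partial\Sigma\ne\emptyset$. Reparametrize both maps to be constant along the lines of a collar. Their common boundary map is homotopic to the constant $y$, because $U$ is $(k-1)$-connected. Insert an admissible null-homotopy and its reverse into the collar. This insertion is thin, as it factors through $\partial\Sigma\times[0,1]$. After discarding a smaller collar on which the two maps agree, we may assume that both equal $y$ near $\partial\Sigma$.

Let $f$ be either map. Take a fine smooth triangulation of $\Sigma$, with $(k-1)$-skeleton $\Sigma'$. A partition of unity supported in the open stars gives, as in Lemma 6, a smooth map $\pi:\Sigma\to\Sigma$. It preserves each simplex and sends a neighbourhood of $\Sigma'$ into $\Sigma'$. It is close to the identity, so $f$ is thinly homotopic to $f\circ\pi$ rel boundary.

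By connectivity there is an admissible homotopy $G$ of $f$, stationary near $\partial\Sigma$, that ends at a map equal to $y$ near $\Sigma'$. Let $\xi$ be a cutoff equal to $1$ near $\Sigma'$ and supported in the interior of $\pi^{-1}(\Sigma')$. The homotopy
$$(x,t)\mapsto G\big(\pi(x),t\xi(x)\big)$$
has image in $f(\Sigma)\cup G(\Sigma'\times[0,1])$, so it is thin. It ends at a map equal to $y$ outside finitely many disjoint discs. An isotopy moves these discs into one fixed oriented coordinate cube.

Thus $f_0$ and $f_1$ become bubbles with the same base point and the same current. Their difference is null, so they are equal in $\Gamma(U)$. A based thin homotopy between them extends over $\Sigma$ by the constant $y$. ∎

## 7. Proof of Theorem 3

We use the following theorem of Alberti, Bianchini and Crippa [ABC, §2]. For $C^2$ maps it follows from Sard's theorem.

> Let $P:\mathbb R^{k+1}\to\mathbb R^k$ be of class $C^{1,1/2}$ and constant outside a compact set. For almost every $x$, the fibre $P^{-1}(x)$ has finite length, $DP$ has rank $k$ at almost every point of the fibre, and each component of the fibre is a point or a simple closed curve.

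**The example.** Choose a smooth bubble $P_0$ in $\mathbb R^k$ and a ball $B$, away from its base point, whose preimage consists of four discs $D_1,\dots,D_4$. We require them to map diffeomorphically onto $B$ with signs $+,-,+,-$. To obtain $P_0$, wrap the cube around a round sphere, project to a hyperplane, and take a sum of two copies.

Choose smooth functions $u,v\ge0$, compactly supported in $B$, such that $uv=0$ and
$$Z=\overline{\{u>0\}}\cap\overline{\{v>0\}}$$
has positive measure. For instance, take a Cantor set of positive length in the first coordinate. Let $u$ be positive over its gaps of even generation and $v$ over its gaps of odd generation. Multiply both by a bump function in the other coordinates.

Define $h_0$ on $D_1,D_2,D_3,D_4$ to be the composition of $P_0$ with
$$u+v,\qquad u,\qquad0,\qquad v,$$
respectively, and let $h_0=0$ elsewhere. Then $f=(P_0,h_0)$ is a smooth bubble in $\mathbb R^{k+1}$.

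The bubble $(P_0,0)$ is null, because its current is a compactly supported $k$-cycle in a $k$-plane. Writing $\operatorname{Gr}$ for the current of a graph over $B$, we get
$$[f]=\operatorname{Gr}(u+v)-\operatorname{Gr}(u)+\operatorname{Gr}(0)-\operatorname{Gr}(v).$$
At each point of $B$, one of $u,v$ vanishes together with its derivative. So the integrands cancel pointwise, and $f$ is null.

**The obstruction.** Suppose that $f$ has a thin null-homotopy of class $C^{1,1/2}$. Project it to $\mathbb R^{k+1}$. We may assume that it fixes the base point and is stationary near its ends. Even a motion of $\partial I$ of rank at most $k-1$ can be removed, since coning it off is thin.

Extend the homotopy to $F=(P,h)$ on $\mathbb R^k\times\mathbb R$, even in $t$ and constant for $|t|\ge1$. Call $x\in B$ *good* if the quoted conclusions hold for $P^{-1}(x)$.

Such a fibre meets $\{t=0\}$ in four points $a_i(x)\in D_i$, and consists of vertical segments near them. So the component through $a_1(x)$ is a simple closed curve. Reflection in $t$ acts on this curve as a nontrivial involution with a fixed point, and hence has exactly two fixed points. Therefore **the component through $a_1(x)$ contains exactly one other $a_i(x)$.**

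Where $DP$ has rank $k$, thinness forces $dh$ to vanish on $\ker DP$. So $h$ is constant along the curve. If $u(x)>0$, the four heights are $u(x),u(x),0,0$, and $a_1(x)$ is joined to $a_2(x)$. If $v(x)>0$, they are $v(x),0,0,v(x)$, and $a_1(x)$ is joined to $a_4(x)$.

Since $Z$ has positive measure, it contains a good point $x$. Approach $x$ by good points where $u>0$. A Hausdorff limit of the corresponding curves is a connected subset of $P^{-1}(x)$ containing $a_1(x)$ and $a_2(x)$. Approaching through $\{v>0\}$ instead connects $a_1(x)$ to $a_4(x)$. One component then contains three of the four points, a contradiction. ∎

For $k=2$, Theorem 2 shows that this same smooth surface has a thin null-homotopy of class $C^{1,\alpha}$ for each $\alpha<1/2$.
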